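Claude

*Autonomous unpublished manuscript*

# Large Deviations of Order $t^2$ in ASEP

**Abstract.** Tracy and Widom [TW1] represented the distribution of the $m$th particle in the asymmetric simple exclusion process (ASEP) by means of a Fredholm determinant, and this led to the law of its typical fluctuations. Here we consider the probability that the process runs ahead of its law of large numbers, which is of order $e^{-ct^2}$. We prove a large deviation principle at this order for the whole height function, for every nonzero asymmetry and every initial profile, and we compute the rate function. The computation is a rigorous solution, in the thermodynamic limit, of the Bethe equations for the current of ASEP on a ring. The Bethe roots are complex, and the method does not require us to locate them.

## I. Introduction

In the asymmetric simple exclusion process, which goes back to Spitzer [Sp], particles on $\mathbb Z$ attempt steps to the right at rate $p$ and to the left at rate $q=1-p$. An attempt succeeds when the target site is empty. We assume $0\le p<q$ and write
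$$\tau=p/q,\qquad \gamma=q-p .$$
The case $p=0$ is TASEP.

A configuration is described by a *height function* $h:\mathbb Z\to\mathbb Z$, where $h(x)-h(x-1)$ is 1 if $x$ is occupied and 0 if not. A jump from $x+1$ to $x$ raises $h(x)$ by one, and the opposite jump lowers it. On large scales $h$ follows the equation $u_t=\gamma u_x(1-u_x)$. For step initial condition, with particles at $\mathbb Z^+$, we let $h(x,t)$ count the particles at or to the left of $x$. The position of the $m$th particle then satisfies $x_m(t)\le x$ exactly when $h(x,t)\ge m$.

For TASEP, Johansson [Jo] used random matrix theory to find both the fluctuations and the large deviations of $x_m(t)$. The two tails are very different. Lagging behind costs $e^{-ct}$, since one slow particle holds back the others, while running ahead costs $e^{-ct^2}$. The path-space theory of the first kind of deviation was begun by Jensen and Varadhan [Va] and completed for TASEP by Quastel and Tsai [QT]. For the second kind, Olla and Tsai [OT] obtained upper and lower bounds for TASEP which do not match. De Gier, Kenyon and Watson [GKW] solved the analogous problem for the five-vertex model, a discrete-time relative of TASEP.

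For general ASEP the determinant of [TW1] gave the fluctuations [TW2], and Das and Zhu [DZh] found the tail of order $t$ for the current. At order $t^2$ we know of no large deviation principle, even for one particle. (For the stochastic six-vertex model there is a one-point result of Das, Liao and Mucciconi [DLM].)

One expects the rate function to come from the largest eigenvalue of a deformed generator on a ring, which is a non-Hermitian XXZ Hamiltonian. Derrida and Lebowitz [DL] computed this eigenvalue for TASEP, where the Bethe equations essentially decouple. For $p>0$ there is a long physics literature [SYY, No, BS, LK], which assumes that the Bethe roots accumulate on a curve in the complex plane. The proofs of such accumulation that we know [Ko, DKKMT] concern the Hermitian case, where the roots are real.

In this paper we determine the limit of that eigenvalue (Section II) and prove the full large deviation principle at order $t^2$ (Section III). In Section IV we deduce the missing tail of $x_m(t)$. Its rate is given by a convex variational problem with a known integrand, which we do not solve in closed form.

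## II. The Largest Eigenvalue

Put $n$ particles on a ring of $L$ sites, and let $Y(t)$ be the net number of leftward jumps up to time $t$. Then $\mathbb E\,e^{sY(t)}$ is a row sum of $e^{tM}$, where $M$ is the generator with its off-diagonal entries $q,p$ replaced by $qe^s,\,pe^{-s}$. Let $E_{L,n}(s)$ be the Perron–Frobenius eigenvalue of $M$, and set
$$\Lambda(\rho,s)=\lim_{L\to\infty,\ n/L\to\rho}\frac{E_{L,n}(s)}L,\qquad 0<\rho<1. \tag{1}$$
In Section III we show, independently of this section, that the limit exists, is nonnegative, and is concave in $\rho$.

The function $E_{L,n}$ is convex and vanishes at $s=0$. It is unchanged by $n\to L-n$ and, on transposing $M$, by $s\to\log\tau-s$. Hence $\Lambda=0$ for $\log\tau\le s\le0$. (When $p=0$ use $Y\ge0$ instead.) It is therefore enough to find $\Lambda$ for $s>0$ and $\rho<1/2$.

The answer involves the operator
$$Kf(\theta)=\frac1{2\pi}\int_0^{2\pi}\frac{1-\tau^2}{1-2\tau\cos(\theta-\theta')+\tau^2}\,f(\theta')\,d\theta',$$
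which multiplies $e^{ik\theta}$ by $\tau^{|k|}$. Given $0<r<1$ and $0<\varphi<\pi$, put
$$y=re^{i\theta},\qquad g(y)=\frac y{1-y},\qquad d(y)=g(y)-g(\tau y).$$
Let $A$ be the arc $|\theta|<\varphi$ and $B$ the complementary arc $\varphi\le\theta\le2\pi-\varphi$. The operator $K1_A$ has sup norm less than one, so
$$D=d+K(1_AD) \tag{2}$$
has a unique continuous solution on the circle. Our first result is the following.

*If*
$$\rho=\frac1{2\pi}\int_{-\varphi}^{\varphi}D\,d\theta,\qquad s=\frac1\pi\int_\varphi^\pi(\pi-\theta)\,\operatorname{Im}D\,d\theta, \tag{3}$$
*then*
$$\Lambda(\rho,s)=\frac\gamma{2\pi}\int_{-\varphi}^{\varphi}d(re^{i\theta})\,D(\theta)\,d\theta. \tag{4}$$
*As $r$ and $\varphi$ vary, the pairs (3) fill the region $0<\rho<1/2$, $s>0$.*

The proof has four steps. We write $\langle f\rangle$ for the mean of $f$ over the circle.

(i) *Properties of $D$.* We have $D(-\theta)=\overline{D(\theta)}$ and $d=(I-K)g$. Taking means in (2) gives $\langle1_BD\rangle=0$, so $\langle D\rangle=\rho$.

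On odd functions, regarded as functions on $(0,\pi)$, the operator $K$ has a nonnegative kernel, because $\cos(\theta-\theta')\ge\cos(\theta+\theta')$. Also $d=(1-\tau)/(y^{-1}+\tau y-1-\tau)$ has positive imaginary part there. Comparing the Neumann series for $D$ with $g=\sum_k K^kd$ gives
$$0<\operatorname{Im}d\le \operatorname{Im}D\le\operatorname{Im}g\qquad(0<\theta<\pi). \tag{5}$$
Define
$$w(\theta)=-i\int_\varphi^\theta D(\theta')\,d\theta'\qquad(0\le\theta\le2\pi). \tag{6}$$
This vanishes at both ends of $B$, and $\operatorname{Re}w'=\operatorname{Im}D$. So if $\delta(\theta)$ is the distance from $\theta$ to the ends of $B$, there are positive constants $c,C$ such that
$$|w|\le C\delta,\qquad \operatorname{Re}w\ge c\delta\ \text{ on }B,\qquad \operatorname{Re}w\le-c\delta\ \text{ on }A. \tag{7}$$
These inequalities take the place of any knowledge of the Bethe roots.

Let $G\ge1$ be the even function solving $G=1+K(1_AG)$. Then $\langle1_BG\rangle=1$, and the symmetry of $K$ gives
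$$\rho=\langle1_AG\,d\rangle=-\langle1_BG\,g\rangle. \tag{8}$$
Differentiate (2) in $\theta$, multiply by $G$ and integrate over $A$. This gives
$$D(\varphi)-D(-\varphi)=\int_AG\,\partial_\theta d\;d\theta-(G(\varphi)-1)\,(D(\varphi)-D(-\varphi)).$$
Since $r\partial_rd=-i\partial_\theta d$, it follows that
$$r\,\partial_r\rho=\pi^{-1}G(\varphi)\operatorname{Im}D(\varphi)>0. \tag{9}$$
By the second form of (8), $\rho$ tends to 0 as $r\to0$ and to $1/2$ as $r\to1$. So each $\rho\in(0,1/2)$ and each $\varphi$ determine $r$, and the dependence is continuous.

Fix $\rho$. As $\varphi\to\pi$, the upper bound in (5) shows that $s\to0$. As $\varphi\to0$ we have $G\to1$, and the first form of (8) forces $r\to1$. Then $s\to\infty$ by the lower bound in (5) and Fatou's lemma, since $\operatorname{Im}d(e^{i\theta})\sim1/\theta$. Thus the pairs (3) fill the stated region.

(ii) *A functional equation.* Let $X$ annihilate constants and multiply $e^{ik\theta}$, $k\ne0$, by $\tau^{|k|}/(1-\tau^{|k|})$. Suppose that a smooth function $W=\sum W_ky^k$ on the circle $|y|=r$ satisfies
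$$e^W=1+C_0\,(1-y)^L\,y^{-n}\,e^{-XW} \tag{10}$$
with $C_0\ne0$. Suppose also that $s_L=\langle W\rangle/L$ is real and $e^{Ls_L}>\tau^n$. Equation (10) is a form of the equation that Prolhac [Pr] found and used to compute the cumulants of the current; see also [La]. We show that any such $W$ produces Bethe roots.

Define
$$Q(y)=y^n\exp\sum_{k\ge1}\frac{W_{-k}\,y^{-k}}{1-\tau^k}\quad(|y|\ge r),\qquad S(y)=\exp\sum_{k\ge1}\frac{W_k\,y^k}{1-\tau^k}\quad(|y|\le r).$$
Multiplying (10) by $y^ne^{XW}$ gives
$$e^{Ls_L}Q(y)S(y)=\tau^nQ(y/\tau)\,S(\tau y)+C_0(1-y)^L, \tag{11}$$
where $\tau^nQ(y/\tau)$ means $y^n$ if $\tau=0$.

Since $S$ has no zeros in the disc, (11) continues $Q$ analytically, one annulus at a time, to all $y\ne0$. Since $\tau^ne^{-Ls_L}<1$, it also shows that $Q$ is bounded near zero. So $Q$ is a monic polynomial of degree $n$, with zeros $y_1,\dots,y_n$ in $|y|<r$.

Set $y=y_i$ and then $y=\tau y_i$ in (11). In each case one term vanishes and the other two do not. Eliminating $S(\tau y_i)$ gives
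$$z_i^L=(-1)^{n-1}\prod_{j\ne i}\frac{y_i-\tau y_j}{y_j-\tau y_i},\qquad z_i=e^{s_L}\frac{1-y_i}{1-\tau y_i}. \tag{12}$$

These are the Bethe equations [GS]. They imply that
$$\psi(x_1,\dots,x_n)=\sum_{\pi\in S_n}\operatorname{sgn}\pi\,\prod_{i<j}(y_{\pi(i)}-\tau y_{\pi(j)})\,\prod_iz_{\pi(i)}^{x_i}$$
satisfies $M\psi=E\psi$ at $s=s_L$, with $E=\gamma\sum_jd(y_j)$. Indeed, each term solves the equation without exclusion. The coefficients give the boundary condition
$$qe^{s_L}\psi(\dots,x,x,\dots)+pe^{-s_L}\psi(\dots,x+1,x+1,\dots)=\psi(\dots,x,x+1,\dots),$$
and (12) gives $\psi(x_1,\dots,x_n)=\psi(x_2,\dots,x_n,x_1+L)$.

By the definition of $Q$ we have $(1-\tau^k)\sum_jy_j^k=-kW_{-k}$. Therefore
$$E=-\gamma\,\Big\langle\frac y{(1-y)^2}\,W\Big\rangle. \tag{13}$$

(iii) *Solution of (10) for large $L$.* Fix $\rho\in(0,1/2)$, $\varphi$, and a sequence $n=n(L)$ with $n/L\to\rho$. Call the given value of the asymmetry $\tau_0$, and let $\tau$ vary in a small complex neighborhood of $[0,\tau_0]$.

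For $f$ in a small ball about zero in the complex space $L^1$ of the circle, solve
$$D_f=d+K(1_AD_f)-i(Kf)',\qquad \langle D_f\rangle=n/L \tag{14}$$
for $D_f$ and for the number $r$ occurring in $d$, which may now be complex. By (9) and the implicit function theorem there is a unique solution near that of (2) and (3). It is holomorphic in $(f,\tau)$, and $f\mapsto D_f$ is Lipschitz from $L^1$ to the sup norm. The ball, the neighborhood and the Lipschitz constant can be chosen independently of $L$ when $L$ is large.

We still have $\langle1_BD_f\rangle=0$. So the function $w_f$ defined from $D_f$ by (6) vanishes at both ends of $B$. If the ball and the neighborhood are small, $w_f$ satisfies (7) with uniform constants. Put
$$\mathcal Tf=L^{-1}\log\big(1+e^{\mp Lw_f}\big),$$
with the principal logarithm, the upper sign on $B$ and the lower sign on $A$.

By (7), the exponent $z=\mp Lw_f$ lies in a fixed convex sector $|z|\le-C\operatorname{Re}z$. There $\log(1+e^z)$ and its derivative are $O(e^{\operatorname{Re}z})$, and $\operatorname{Re}z\le-cL\delta(\theta)$. Hence
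$$\|\mathcal Tf\|_1\le CL^{-2},\qquad \|\mathcal Tf_1-\mathcal Tf_2\|_1\le CL^{-1}\|f_1-f_2\|_1 .$$
For large $L$ the iterates of $\mathcal T$, started from zero, converge to a fixed point $f$ which is holomorphic in $\tau$. For real $\tau$ the iteration preserves the symmetry $f(-\theta)=\overline{f(\theta)}$, so $r$ is real.

Let $W=L(1_Bw_f+f)$. Since $\langle D_f\rangle=n/L$, the function $e^{Lw_f}$ is periodic, and $W$ is a smooth periodic logarithm of $1+e^{Lw_f}$. Inverting $I-K$ on functions of mean zero turns (14) into
$$iw_f'=g+n/L-iL^{-1}(XW)'.$$
Integrating gives $e^{Lw_f}=C_0(1-y)^Ly^{-n}e^{-XW}$, which is (10).

For $\tau\in[0,\tau_0]$ the number $s_L$ is real, and as $L\to\infty$,
$$s_L\to\langle1_Bw\rangle=\frac1\pi\int_\varphi^\pi\operatorname{Re}w\,d\theta=s>0,$$
uniformly in $\tau$. So (ii) applies. By (13) and an integration by parts,
$$\frac EL\to-\gamma\langle1_B\,gD\rangle=\gamma\langle1_A\,d\,D\rangle. \tag{15}$$
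The last equality follows from (2) and $\langle gd\rangle=0$.

(iv) *$E$ is the largest eigenvalue.* Fix a large $L$ and first let $\tau=0$. Then $(Kf)'=0$, so the construction needs no iteration and works for every $\varphi\in(0,\pi)$.

Write $y_*=re^{i\varphi}$. By (11), the $y_j$ are the zeros in $|y|<r$ of
$$y^n(1-y_*)^L+y_*^n(1-y)^L.$$
This polynomial has no zeros on $|y|=r$. So symmetric polynomials in the $y_j$ are real-analytic in $\varphi$, and so is $E$. The same holds for $s_L$, since (12) gives $\prod_j|z_j|=1$.

The condition $w(2\pi-\varphi)=0$ reads $\arg(1-y_*)=-(n/L)(\pi-\varphi)$. As $\varphi\to0$ we have $y_*\to1$ by (i). The $L$ zeros tend to 1, and the corresponding values of $(1-y)/|1-y_*|$ tend to the roots of $\zeta^L=(-1)^{n-1}$. The zeros inside the circle correspond to the roots with $\operatorname{Re}\zeta>\cos(\pi n/L)$, which are
$$\zeta_j=e^{\pi i(2j-n-1)/L},\qquad j=1,\dots,n.$$
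Since $\prod|z_j|=1$, we get $z_j\to\zeta_j$. So $\psi$ tends to $\det(\zeta_j^{x_k})$, a nonzero multiple of the positive vector
$$\prod_{k<l}\sin\frac{\pi(x_l-x_k)}L .$$

Thus for small $\varphi$ the vector $\psi$ is not orthogonal to the positive left eigenvector of $M$, and $E=E_{L,n}(s_L)$. The Perron–Frobenius eigenvalue is simple, hence analytic in the entries of $M$. So the equality holds for all $\varphi$.

The vector $\Psi=\psi\prod_{i<j}(y_i-y_j)$ is symmetric in the roots. At $\tau=0$ it is analytic in $\varphi$, and it is nonzero for small $\varphi$. Discard the countably many $\varphi$ at which it vanishes for some $L$.

For any other $\varphi$, we have $\Psi\ne0$ for small $\tau$, because the coefficients of $Q$ are continuous in $\tau$. Then $E$ is an eigenvalue, and it is the Perron–Frobenius one by continuity and simplicity. Both sides of $E=E_{L,n}(s_L)$ are analytic in $\tau\in[0,\tau_0]$, so the equality holds at $\tau_0$.

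The convergence in (1) is locally uniform in $s$, by convexity. Hence (15) proves (4), and the discarded values of $\varphi$ follow by continuity. ∎

**Remark.** We shall need the behavior for small $s$. Fix $\rho$, put $\chi=\rho(1-\rho)$, and let $b=\pi-\varphi\to0$. By (8), $r/(1+r)\to\rho$. Equation (2) may be written
$$D=g+\rho-X(1_BD).$$
The kernel of $X$ is smooth, so $D$ is bounded in $C^1$. Since $D$ has mean zero on $B$, it is $O(b)$ there, and then $X(1_BD)=O(b^3)$ in $C^1$.

If $\bar g$ is the average of $g$ over $B$, it follows that $D=g-\bar g+O(b^4)$ on $B$ and $\rho=-\bar g+O(b^3)$. Insert the Taylor expansion of $g$ about $\theta=\pi$ into $s=i\langle1_B(\theta-\pi)D\rangle$ and $\Lambda=-\gamma\langle1_B(g-\bar g)D\rangle$. This gives
$$s=\frac{\chi b^3}{3\pi}+O(b^5),\qquad \Lambda-\gamma\chi s=\frac{\gamma\chi^3b^5}{15\pi}+O(b^6).$$
Hence
$$\Lambda(\rho,s)=\gamma\chi s+\tfrac15\gamma\,(3\pi)^{2/3}\chi^{4/3}s^{5/3}+O(s^2)\qquad(s\downarrow0). \tag{16}$$
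The estimates are uniform as $\rho\uparrow1/2$, since $B$ stays away from the pole of $g$. So (16) holds for all $\rho\in(0,1)$.

## III. The Large Deviation Principle

Set $\Lambda(0,s)=\Lambda(1,s)=0$ and
$$\sigma(\rho,J)=\sup_{s\in\mathbb R}\,\big(sJ-\Lambda(\rho,s)\big).$$
Consider a sequence of ASEPs on $\mathbb Z$ with deterministic initial conditions. Let $u_N(x,t)=N^{-1}h(Nx,Nt)$, interpolated linearly between integer values of $Nx$ and of $Nt$. Assume that $u_N(\cdot,0)\to u_0$ locally uniformly. Our main result is the following.

*The laws of $u_N$ satisfy the large deviation principle with speed $N^2$ on $C(\mathbb R\times[0,T])$, with the topology of locally uniform convergence. The rate function has compact level sets. It equals*
$$I(u)=\int_0^T\!\!\int_{\mathbb R}\sigma(u_x,u_t)\,dx\,dt \tag{17}$$
*if $u(\cdot,0)=u_0$, $0\le u_x\le1$ and $u_t$ is locally integrable, and it is infinite otherwise.*

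The plan is the one used for random surfaces [CKP, LT]: define a local cost, cut for the upper bound, and glue for the lower bound. We then identify the local cost on the ring.

We construct the process from independent Poisson *marks* on the lines $\{x\}\times\mathbb R$, with up-marks of rate $q$ and down-marks of rate $p$. At a mark, $h(x)$ moves one unit in the indicated direction, provided the result is a height function. This rule is monotone and commutes with adding constants. So the sup distance between two processes driven by the same marks does not increase.

A *trajectory* is a right-continuous, piecewise constant family of height functions that changes at one site at a time, by one unit. It *obeys the marks* on a set if, on that set, it follows the above rule at every mark and makes no other jumps.

(i) *Compactness and regularity.* The difference of two height functions is 1-Lipschitz. So if $|h(x,t')-h(x,t)|\ge\varepsilon N$, then at least $\varepsilon^2N^2/2$ marks lie between times $t$ and $t'$ within distance $\varepsilon N$ of $x$. By the Poisson tail bound, the probability that this happens for some $|x|\le RN$ and $|t'-t|\le\delta N$ is at most $e^{-C(\delta)N^2}$ for large $N$, where $C(\delta)\to\infty$ as $\delta\to0$.

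Thus the $u_N$ are exponentially tight, and the interpolation is immaterial. Put
$$I^-(u)=\sup_U\,\liminf_N\,\frac{-\log\mathbb P(u_N\in U)}{N^2},$$
where $U$ runs over neighborhoods of $u$, and define $I^+$ likewise with $\limsup$. It suffices to prove $I^+\le I\le I^-$ [DZe, Theorem 4.1.11 and Lemma 1.2.18].

Suppose $I^-(u)<\infty$. Clearly $u(\cdot,0)=u_0$ and $0\le u_x\le1$, and $u$ is nondecreasing in $t$ if $p=0$. The total jump rate of $h(x)$ is at most the number of particles in $\{x,x+1\}$, and at most the number of holes there. For smooth $\phi$ with compact support in $\mathbb R\times(0,T)$, the exponential martingale of $\sum_x\int\phi(x/N,t/N)\,dh(x,t)$ therefore gives
$$-\iint\phi_t\,u\le I^-(u)+2\iint(e^{|\phi|}-1)\,u_x .$$
The same holds with $1-u_x$ in place of $u_x$.

Hence $u_t$ is a measure. Its total variation on a bounded open set $U$ is at most $a^{-1}\big(I^-(u)+2e^a\iint_Uu_x\big)$ for every $a>0$, and similarly with $1-u_x$. So $u_t$ is a locally integrable function, and it vanishes almost everywhere on the set where $u_x\in\{0,1\}$.

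(ii) *The local cost and the upper bound.* Let $\mathcal O=(0,1)\times\mathbb R$ if $p>0$, and $\mathcal O=(0,1)\times(0,\infty)$ if $p=0$. For $k=(\rho,J)\in\mathcal O$, let $\mathcal A_\ell(k,\varepsilon)$ be the event that some trajectory on $[0,\ell]^2$ obeys the marks in the open square and stays within $\varepsilon\ell$ of an affine function with gradient $k$. This event depends only on the marks in the square. Define
$$\sigma_*(k)=\lim_{\varepsilon\downarrow0}\,\liminf_{\ell\to\infty}\,\frac{-\log\mathbb P(\mathcal A_\ell(k,\varepsilon))}{\ell^2},$$
which is lower semicontinuous on $\mathcal O$. Outside $\mathcal O$, set $\sigma_*(\rho,0)=0$ for $0\le\rho\le1$, and $\sigma_*=\infty$ elsewhere. Let $I_*$ be (17) with $\sigma_*$ in place of $\sigma$. We claim that
$$I^-\ge I_* . \tag{18}$$

We may assume $I^-(u)<\infty$. By (i), only the set where $\nabla u\in\mathcal O$ contributes to $I_*(u)$.

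The function $u$ is differentiable at each Lebesgue point of $\nabla u$. Indeed, the rescaled difference between $u$ and the candidate tangent plane is 1-Lipschitz in $x$, and its gradient tends to zero in $L^1$. Averaging over short $x$-intervals shows that its oscillation tends to zero.

Fix a bounded region and numbers $a,\delta>0$. At such a point, with gradient $k\in\mathcal O$, choose $\varepsilon$ so that the $\liminf$ above exceeds $\min(\sigma_*(k),a)-\delta$. On every small enough square centered at the point, $u$ differs from its tangent plane by at most $\varepsilon/2$ times the side. For almost every point, the average of $\min(\sigma_*(\nabla u),a)$ over small squares is also within $\delta$ of its value at the center.

By Vitali's theorem, finitely many disjoint squares of this kind cover the relevant part of the region, up to area $\delta$. If $u_N$ is close enough to $u$, the corresponding translates of the events $\mathcal A_\ell$ all occur. They are independent. Multiplying their probabilities, letting $\delta\to0$, and then enlarging $a$ and the region gives (18).

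(iii) *Gluing.* Let $v$ be continuous on $\Omega=[-R,R]\times[0,T]$ and affine on each of finitely many polygons, with gradients in $\mathcal O$. Put $V(x,t)=Nv(x/N,t/N)$. We prove the following statement.

*For each $\delta>0$ there is a constant $C$ such that, for large $N$, with probability at least*
$$\exp\Big(-N^2\iint_\Omega\sigma_*(\nabla v)-\delta N^2\Big), \tag{19}$$
*some trajectory on $N\Omega$ starts from $\lfloor V(\cdot,0)\rfloor$, stays within $C$ of $V$, and obeys the marks in the interior.*

Call this event $\mathcal E$. We may assume that the integral is finite. Choose $\kappa>0$ with $2\kappa\le v_x\le1-2\kappa$, and also $v_t\ge\kappa$ if $p=0$. Take $\varepsilon$ much smaller than $\kappa^2$. For each polygon, with gradient $k$, choose a large $\ell$ such that
$$\mathbb P(\mathcal A_\ell(k,\varepsilon))\ge e^{-\ell^2(\sigma_*(k)+\varepsilon)}.$$
Tile the dilated polygon by squares of side $\ell$, leaving out area $O(N)$. Let $\mathcal A$ be the intersection of the corresponding independent events. On $\mathcal A$, each square carries a trajectory $h^\square$ that obeys the marks and is within $\varepsilon\ell+1$ of $V$.

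To join these trajectories, let $V^\pm=V$ outside the squares, and inside each square let
$$V^\pm=V\pm\kappa\,\big(\operatorname{dist}(\cdot,\partial\square)-2\big)_+ .$$
The $x$-increments of $V^\pm$ lie in $[\kappa,1-\kappa]$, and $V^\pm$ are nondecreasing in $t$ if $p=0$. Choose $\Delta<1$, depending only on $v$, so that $V^\pm$ vary by less than $\kappa/2$ in time $\Delta$. Then, from time $j\Delta$ to time $(j+1)\Delta$, each of the height functions $\lfloor V^\pm\rfloor$ changes by at most one at each site, and never at two adjacent sites. These changes can therefore be made in any order.

Call $\{x\}\times(j\Delta,(j+1)\Delta]$ a *cell*. Let $Z$ be the union of all cells, except those lying in a square at distance more than $\sqrt\varepsilon\,\ell$ from its boundary. Its total length satisfies
$$|Z|\le C\sqrt\varepsilon\,N^2+O(N).$$
Place an independent copy of the marks on $Z$. With probability at least $e^{-C|Z|}$, every cell of $Z$ receives a new mark of each type that has positive rate. In these two bounds $C$ does not depend on $\varepsilon$.

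On that event, define trajectories $a^\pm$ that equal $\lfloor V^\pm\rfloor$ at the times $j\Delta$. In a cell of $Z$, a required change is made at the first new mark of the right type. In the other cells it is made at an arbitrary time, the same for $a^+$ and $a^-$. Then $a^-\le a^+$, with equality outside the squares and near their boundaries.

Let $H$ be the median of $a^-,h^\square,a^+$ in each square, and let $H=a^\pm$ elsewhere. The median of three height functions is a height function, so $H$ is a trajectory. It stays within a bounded distance of $V$. At and next to the cells outside $Z$ we have $a^-<h^\square<a^+$, because $\kappa\sqrt\varepsilon\,\ell$ is much larger than $\varepsilon\ell+1$. There $H=h^\square$, so $H$ obeys the original marks off $Z$.

On $Z$, every jump of $H$ occurs at an old or new mark of the right type. If we keep just those marks of $Z$ at which $H$ jumps, we obtain a configuration of marks in $\mathcal E$.

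Now count the subsets of the old and new marks in $Z$ which, together with the marks outside $Z$, give a configuration in $\mathcal E$. The old and new marks form a Poisson process of twice the original intensity. So the expected number of such subsets is $e^{|Z|}\,\mathbb E(2^\nu;\mathcal E)$, where $\nu$ is the number of original marks in $Z$. By Hölder's inequality, for $0<\alpha<1$,
$$\mathbb P(\mathcal A)\,e^{-C|Z|}\le e^{|Z|}\,\mathbb E(2^\nu;\mathcal E)\le e^{C_\alpha|Z|}\,\mathbb P(\mathcal E)^{1-\alpha}.$$
Taking $\alpha$ small, then $\varepsilon$ small, and then $N$ large gives (19).

We also need a version with fixed ends. Let $b^+$ and $b^-$ be the highest and lowest height functions on $[-RN,RN]$ that agree with $h(\cdot,0)$ at the two end sites. Each consists of one piece of slope 0 and one of slope 1.

Replace $H$ by the median of $b^-,H,b^+$. Add to $Z$ the cells at the end sites, those near the corners of $b^\pm$, and those on which $V$ comes within a sufficiently large constant of $b^+$ or $b^-$. There are only $O(N)$ of these, since $2\kappa\le v_x\le1-2\kappa$. Off $Z$, the new trajectory agrees locally with $H$, or with a full or empty configuration, so it obeys the marks.

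The same count then gives (19) for the following event: there are no marks at the end sites, and the ASEP started from the median of $b^-,\lfloor V(\cdot,0)\rfloor,b^+$ stays within $C$ of the median of $b^-,V,b^+$.

(iv) *Identification of the local cost.* An affine function with gradient $\lambda k_1+(1-\lambda)k_2$ is a uniform limit of functions whose gradients equal $k_1$ and $k_2$ on alternating strips, in proportions $\lambda$ and $1-\lambda$. So (iii) shows that $\sigma_*$ is convex on $\mathcal O$.

Change the rates to $p',q'$, and start from the Bernoulli measure of density $\rho$. By the hydrodynamic law of large numbers [Re], the event $\mathcal A_\ell(k,\varepsilon)$ with $k=(\rho,(q'-p')\rho(1-\rho))$ then has probability tending to one. The entropy inequality for the marks gives
$$\sigma_*(k)\le q'\log\frac{q'}q-q'+q+p'\log\frac{p'}p-p'+p, \tag{20}$$
where we take $p'=0$ and omit the $p$-terms if $p=0$.

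So $\sigma_*$ is finite, and hence continuous, on $\mathcal O$. It vanishes on the parabola $J=\gamma\rho(1-\rho)$, and by convexity for $0<J\le\gamma\rho(1-\rho)$. The points outside $\mathcal O$ at which we set $\sigma_*=0$ are limits of these zeros. Therefore $\sigma_*$ is convex on the whole plane.

Now consider the ring, that is, periodic marks and heights with $h(x+L)=h(x)+n$. Take $N=L$ and $h(x,0)=\lfloor nx/L\rfloor$. Steps (i) and (ii) apply unchanged, and so does the proof of (19) with $V=nx/L+Jt$.

The variable $L^{-2}Y(LT)$ is, up to a negligible error, the integral of $u_L(x,T)-u_L(x,0)$ over one period. Also $|Y|$ is bounded by the number of marks, which supplies the moment condition in Varadhan's lemma. That lemma, with (18) and Jensen's inequality for the upper bound and (19) for the lower bound, gives
$$\lim L^{-2}\log\mathbb E\,e^{sY(LT)}=T\sup_J\,\big(sJ-\sigma_*(\rho,J)\big).$$

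Two initial heights on the ring can be shifted to lie within $L$ of each other, and they then stay so. Thus changing the initial configuration changes $Y$ by at most $2L^2$. Since $e^{tE_{L,n}(s)}$ lies between the smallest and largest row sums of $e^{tM}$,
$$\big|\log\mathbb E\,e^{sY(LT)}-LT\,E_{L,n}(s)\big|\le2|s|L^2 .$$
Letting $L\to\infty$ and then $T\to\infty$, we find that the limit (1) exists and that
$$\Lambda(\rho,s)=\sup_J\,\big(sJ-\sigma_*(\rho,J)\big).$$

This is nonnegative and concave in $\rho$, as asserted in Section II. Since $\sigma_*(\rho,\cdot)$ is convex and lower semicontinuous, Legendre duality gives $\sigma_*=\sigma$ for $0<\rho<1$. For $\rho=0,1$ the two definitions agree directly. So (18) says that $I\le I^-$.

The row sums of $M$ are at most $(e^{|s|}-1)\min(n,L-n)$. Taking $s=\pm1$ in the definition of $\sigma$ therefore gives
$$\sigma(\rho,J)\ge|J|-2\min(\rho,1-\rho). \tag{21}$$

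(v) *The lower bound.* Suppose $I(u)<\infty$. The scaling limits of $b^\pm$ are
$$\beta^+(x)=\min\big(u_0(R),\,u_0(-R)+R+x\big),\qquad \beta^-(x)=\max\big(u_0(-R),\,u_0(R)-R+x\big).$$
Let $u^R$ be the median of $\beta^-,u,\beta^+$. We claim that $u^R\to u$ locally uniformly as $R\to\infty$. For this it is enough that $u$ take its values in the closure of the range of $u_0$, and $x-u$ in the closure of the range of $x-u_0$.

Suppose, for instance, that $a=\sup u_0$ is finite and $u(x_0,t_0)>a+c$ with $c>0$. Let $U$ be the set where $x>x_0$ and $a<u<a+c$. For each $x>x_0$ the function $u(x,\cdot)$ crosses the interval $(a,a+c)$, so $\iint_U|u_t|=\infty$. But $\iint_Uu_x\le cT$. By (21) this contradicts $I(u)<\infty$. The other three cases are the same.

Next we approximate $u$ on $\Omega$. Extend it to be constant in time for $t<0$ and $t>T$, which costs nothing, and mollify. Then take a convex combination giving small weight to $x/2+\gamma t/4$, which has zero cost. By convexity, the cost on $\Omega$ is still at most $I(u)$. The resulting function is smooth, and its gradient on $\Omega$ lies in a compact subset of $\mathcal O$.

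Interpolating on a fine triangulation gives a piecewise affine $v$, as close to $u$ as we like, with
$$\iint_\Omega\sigma(\nabla v)\le I(u)+\delta.$$

Apply the version of (iii) with fixed ends. It concerns an ASEP whose rescaled initial condition, extended by $h(\cdot,0)$ outside the interval, is uniformly close to the given one. With probability at least $e^{-N^2(I(u)+2\delta)}$ this process stays close to $u^R$ on $\Omega$. Driven by the same marks, the given process stays close to it.

Given a neighborhood of $u$, we choose first $R$ large and then $v$ close to $u$. This proves $I^+(u)\le I(u)$. ∎

**Remark.** We have $\sigma(\rho,J)=0$ for $0\le J\le\gamma\chi$, where $\chi=\rho(1-\rho)$. By (16), $\sigma$ is positive for $J>\gamma\chi$, and
$$\sigma(\rho,J)\sim\frac{2\sqrt3}{5\pi}\,\frac{(J-\gamma\chi)^{5/2}}{\gamma^{3/2}\chi^2}\qquad(J\downarrow\gamma\chi).$$
This is the $5/2$ law found for TASEP in [DL] and predicted for ASEP in [LK]. When $p>0$, the symmetry $s\to\log\tau-s$ gives the cost of negative currents: $\sigma(\rho,-J)=\sigma(\rho,J)+J\log(q/p)$.

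## IV. The $m$th Particle

We return to step initial condition and to the probability represented in [TW1]. Let $m/t\to\mu>0$ and $x/t\to\xi$, and put
$$\mu_0(\xi)=\max_{0\le\rho\le1}\big(\rho\xi+\gamma\rho(1-\rho)\big).$$
This is the typical height, equal to $(\xi+\gamma)^2/4\gamma$ when $|\xi|\le\gamma$. The result is that
$$\lim_{t\to\infty}\frac1{t^2}\log\mathbb P\big(x_m(t)\le x\big)=-\Phi(\xi,\mu), \tag{22}$$
*where*
$$\Phi(\xi,\mu)=\min\Big\{\int_0^1\!\!\int_{\mathbb R}\sigma(u_x,u_t)\,dx\,dt\ :\ u(x,0)=x_+,\ \ u(\xi,1)\ge\mu\Big\}.$$
*The function $\Phi$ is finite and convex in $\mu$, and it is positive exactly when $\mu>\mu_0(\xi)$.*

Convexity follows from that of $\sigma$. For finiteness, consider the fan
$$u(x,t)=\max_{0\le\rho\le1}\big(\rho x+a\,t\,\rho(1-\rho)\big).$$
It satisfies $u_t=a\,u_x(1-u_x)$ and equals $x_+$ for $|x|\ge at$. By (20) its cost is finite, and $u(\xi,1)\ge\mu$ when $a$ is large.

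So $\Phi$ is continuous in $\mu$. The event in (22) is $h(x,t)\ge m$. The upper and lower bounds of Section III, applied with $N=t$ and $T=1$, therefore have the same limit, and this is (22).

Taking $a=\gamma$ shows that $\Phi=0$ for $\mu\le\mu_0(\xi)$. Conversely, suppose $\Phi=0$. The minimum is attained, since the level sets of $I$ are compact. By the last remark, a minimizer satisfies $u_t\le\gamma u_x(1-u_x)$ almost everywhere, and hence $u_t+\xi u_x\le\mu_0(\xi)$. Integrating along lines parallel to $x=\xi t$, and using continuity, gives $\mu\le u(\xi,1)\le\mu_0(\xi)$. ∎
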